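\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\bx}{\mathbf x}
\newcommand{\avg}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\title{Growth of Finite Energy Solutions to the Kuramoto--Sivashinsky Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Cauchy problem for the Kuramoto--Sivashinsky equation on the real line and show that solutions of finite energy need not stay bounded. There are arbitrarily small Schwartz data whose solutions reach the amplitude $c\sqrt{\log t}$ by every large time $t$. Moreover, the solution is unbounded for a dense $G_\delta$ set of data in $L^2$. Combined with a recent upper bound, our construction gives solutions whose amplitude lies between two positive powers of $\log t$ at all large times.
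\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Problems}

The slope of a flame front, or the disturbance of a falling film, is modelled by the Kuramoto--Sivashinsky equation
\begin{equation}\label{KS}
u_t+uu_x+u_{xx}+u_{xxxx}=0,\qquad x\in\R,\ t>0,
\end{equation}
with $u(\cdot,0)=u_0$. The second derivative amplifies long waves, the fourth derivative damps short waves, and the convection carries energy from the former to the latter. For $u_0\in L^2(\R)$ the energy identity
\begin{equation}\label{energy}
\frac12\frac{d}{dt}\int u^2\,dx=\int (u_x^2-u_{xx}^2)\,dx\le\frac14\int u^2\,dx
\end{equation}
gives a unique global solution. It is smooth for $t>0$, and $u_0\mapsto u(t)$ is continuous from $L^2$ to $L^\infty$.

In simulations the instability saturates, and one sees a chaotic cellular pattern with amplitude of order one, however large the region that it fills \cite{WH}. This raises the following questions.
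\begin{enumerate}
\item Is every solution with $u_0\in L^2(\R)$ bounded on $\R\times[1,\infty)$?
\item Is this true at least for data which are small, smooth and rapidly decreasing?
\item If not, are the unbounded solutions exceptional?
\end{enumerate}
We show that the answer to all three is no, and we give a rate of growth.

There are two difficulties. First, one needs a mechanism which increases the amplitude without creating the large gradients on which the dissipation acts. We find it in the slow modulation of small cellular waves, whose wavelength and mean velocity behave like conjugate harmonic functions. Second, the resulting motion is very unstable. It takes a long time, and errors grow at a rate of order one throughout. Thus an approximate solution does not suffice. The motion has to be realized by an exact solution, and this solution has to be reached from data whose $L^2$ norm on the whole line is very small.

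\subsection{Reviews of Related Works}

Most of the theory concerns $L$-periodic solutions with zero mean. An absorbing ball was found by Nicolaenko, Scheurer and Temam \cite{NST} for odd solutions, and by Collet, Eckmann, Epstein and Stubbe \cite{CEES} and Goodman \cite{Good} in general. The dependence of the bounds on $L$ was improved in \cite{GO,BG} and recently in \cite{IKX}. Otto \cite{Otto} and Goldman, Josien and Otto \cite{GJO} bounded space-time averages of derivatives by powers of $\log L$. For steady solutions, Michelson \cite{Mich} proved a bound independent of $L$. The question of such a pointwise bound for time-dependent solutions is discussed, for example, in \cite{CT}.

Less is known on the line. Van Baalen and Eckmann \cite{vBE} showed that arbitrarily large limits at $x=\pm\infty$ persist in time. Their solutions are large because their data are large. The result closest to ours is due to Li, Ke, Qiu and Zhang \cite{LKQZ}, who prove that
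\begin{equation}\label{upper}
\|u(t)\|_{L^\infty(\R)}\le C_S(1+\log t)^{13}\qquad\text{for } t>2,\quad \|u_0\|_{L^2(\R)}\le S .
\end{equation}
Our result shows that a growing factor is necessary in \eqref{upper}, for every $S>0$ and even along a single solution.

The modulation equations for cellular solutions of \eqref{KS} go back to Frisch, She and Thual \cite{FST}; see \cite{NR,BJNRZ} for their relation to stability. The use of the phase as a coordinate is standard in modulation theory \cite{DSSS}. Modulation equations have been justified in other models, on their natural time scale, by working with analytic functions \cite{DS,HRS}. We also use H\"ormander's method of convex weights and duality \cite{Hor}, the parameter trick for analyticity \cite{Ang,EPS}, and the idea of Palis's inclination lemma \cite{Pal}. The versions which we need are proved below.

\subsection{Lagrangian Formulation, Methodology and Results}

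For $a>1$ close to $1$, equation \eqref{KS} has a small steady solution $U(x/a;a)$, where $U(\theta;a)$ is $2\pi$-periodic in $\theta$. We work in a coordinate which moves with its cells. Let $x=X(\theta,t)$ with
\begin{equation}\label{X}
X_\theta=a,\qquad X_t=m+\sigma .
\end{equation}
Here $a(\theta,t)$ is the local stretching, $m(\theta,t)$ is the local mean of $u$, and $\sigma$ is a small correction. With $D=a^{-1}\partial_\theta$, equation \eqref{KS} becomes
\begin{equation}\label{Lag}
\cK u:=u_t+(u-m-\sigma)Du+D^2u+D^4u=0 .
\end{equation}
Substitute $u\approx m+U(\theta;a)$ and average over a cell. Writing $y$ for the slow variable, one obtains formally
\begin{equation}\label{Wh}
a_t=m_y,\qquad m_t+\Gamma(a)_y=0,\qquad
\Gamma'(a)=\frac1{2a}\frac{d}{da}\avg{U^2},
\end{equation}
where $\avg{\cdot}$ denotes the average in $\theta$. For small cells $\Gamma'>0$, so \eqref{Wh} is elliptic. On a circle of $N$ cells it has a solution for $t<0$, modelled on the complex logarithm, in which $a$ varies by $O(\delta)$ while $m$ reaches the size $\delta\log N$. The size of $m$ does not affect the coefficients in \eqref{Lag}.

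The proof has four steps.
\begin{enumerate}
\item We correct the solution of \eqref{Wh} so that the error in \eqref{Lag} is exponentially small in $|t|$.
\item We remove this error inside a backward cone by a Carleman estimate. Disturbances of size $A$ travel with speed $O(A)$, so a cone of aperture $CA$ is enough to reach the amplitude $A$. The estimate requires $\delta A\ll1$, and this leads to $A\simeq\sqrt{\log N}$.
\item We join the resulting motion to the orbit along which the cells grow out of $u=0$. It can then be started from data of size $e^{-cN}$, and made to peak at any prescribed time between $N^4$ and $2N^4$.
\item We cut off these data at the distance $N^{10}$ and place infinitely many of them along the line.
\end{enumerate}

Section \ref{sec:main} contains the theorems and some preliminary lemmas. The first two steps are carried out in Sections \ref{sec:mod} and \ref{sec:apriori}, and the last two in Section \ref{sec:grow}.

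\section{Main Theorems and Preliminaries}\label{sec:main}

We write $\T=\R/2\pi\Z$ and $\T_N=\R/2\pi N\Z$. The integer $N$ is always sufficiently large, and
\[
\ell=N^{3/4}.
\]
The notation $F\lesssim G$ means $F\le CG$. The positive constants $c,C$ may change from line to line. They do not depend on $N$, or on the parameters $\delta,\Lambda,A$ introduced later.

\begin{thm}\label{thm:main}
There is a constant $c_*>0$ with the following property. For every $\phi\in C_c^\infty(\R)$, including $\phi=0$, and every neighbourhood of $\phi$ in the Schwartz space, there is a $u_0$ in this neighbourhood whose solution satisfies, at each sufficiently large $t$,
\begin{equation}\label{alt}
\|u(t)\|_{L^\infty}\ge c_*\sqrt{\log t}\qquad\text{or}\qquad\sup_{0\le s\le t}\|u(s)\|_{L^\infty}>t .
\end{equation}
In particular, $\sup_{0\le s\le t}\|u(s)\|_{L^\infty}\ge c_*\sqrt{\log t}$ for all large $t$.
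\end{thm}

\begin{thm}\label{thm:generic}
For all $u_0$ in a dense $G_\delta$ subset of $L^2(\R)$,
\[
\limsup_{t\to\infty}\frac{\|u(t)\|_{L^\infty}}{\sqrt{\log t}}\ge\frac{c_*}2 .
\]
\end{thm}

The proofs of these two theorems do not use \eqref{upper}. That bound excludes the second alternative in \eqref{alt}, and so gives the following.

\begin{thm}\label{thm:two}
The solutions in Theorem \ref{thm:main} satisfy, for all large $t$,
\[
c_*(\log t)^{1/2}\le\|u(t)\|_{L^\infty}\le C(u_0)(\log t)^{13}.
\]
\end{thm}

\begin{rmk}
We do not claim that the exponent $1/2$ is optimal. Our data do not have compact support, and the theorems do not decide that case.
\end{rmk}

The first lemma describes the cells. The linearization about $U(\cdot\,;a)$ is $\partial_t+\cL_a$, where
\[
\cL_aw=a^{-4}w_{\theta\theta\theta\theta}+a^{-2}w_{\theta\theta}+a^{-1}(Uw)_\theta .
\]

\begin{lm}[Cellular States]\label{lm:cell}
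Let $a_*>1$ be close enough to $1$. For $a$ near $a_*$ there are smooth odd functions $U(\cdot\,;a)$ on $\T$, analytic in $a$, such that $U(x/a;a)$ is a steady solution of \eqref{KS}. Put $U_*(x)=U(x/a_*;a_*)$ and $\cL=\cL_{a_*}$, and let $\cL_\xi=e^{-i\xi\theta}\cL e^{i\xi\theta}$ act on $L^2(\T)$, for $|\xi|\le1/2$. Then the following hold.
\begin{enumerate}
\item[a)] $c_0^2:=\Gamma'(a_*)>0$. We take $c_0>0$.
\item[b)] On the functions in $L^2(\T)$ with zero mean, $\cL$ has the algebraically simple eigenvalue $0$, with eigenfunction $U_\theta$. The rest of its spectrum lies in $\{\Re\mu>0\}$.
\item[c)] There are $\mu_0>0$ and a $2\pi a_*$-periodic solution $g(x,s)$, $s\in\R$, of \eqref{KS} with
\[
\|g(s)\|_{C^1}\le1,\qquad \|g(s)\|_{C^1}\lesssim e^{\mu_0s},\qquad\|g(s)-U_*\|_{C^1}\lesssim e^{-\mu_0s}.
\]
\item[d)] Each $\cL_\xi$ has at most three eigenvalues in the strip $|\Re\mu|\le1/20$. In this strip,
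\[
\|(\cL_\xi-\mu)^{-1}\|_{L^2\to H^4}\lesssim1+\operatorname{dist}(\mu,\operatorname{spec}\cL_\xi)^{-3}.
\]
The same holds for the adjoint.
\item[e)] For almost every $\kappa\in(0,1/20)$, there are only finitely many pairs $(\xi,\mu)$ with $\mu\in\operatorname{spec}\cL_\xi$ and $\Re\mu=-\kappa$. At each of them $|\xi|<1/3$, $\mu$ is algebraically simple, and $\Re\,d\mu/d\xi\ne0$.
\end{enumerate}
\end{lm}

\begin{proof}
Consider the evolution of odd functions of $\theta=x/a\in\T$. At $a=1$ the linearization about zero has the kernel $\R\sin\theta$, and all the other modes decay. We apply the center manifold theorem \cite[Chapter 6]{Hen}, with the symmetry $\theta\mapsto\theta+\pi$. At $a=1$ the manifold is
\[
\varepsilon\sin\theta-\frac{\varepsilon^2}{24}\sin2\theta+O(\varepsilon^3),
\]
and the reduced equation, which is odd in $\varepsilon$, is
\[
\dot\varepsilon=(a^{-2}-a^{-4})\varepsilon-\frac{\varepsilon^3}{48}+O\bigl(|a-1||\varepsilon|^3+|\varepsilon|^5\bigr).
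\]
This is a supercritical pitchfork. Along the branch,
\[
a^2=1+\frac{\varepsilon^2}{48}+O(\varepsilon^4),\qquad\avg{U^2}=\frac{\varepsilon^2}{2}+O(\varepsilon^4),
\]
and these expansions can be differentiated in $\varepsilon$. This gives a). The orbit of the reduced equation from $0$ to the positive equilibrium gives c).

The equilibrium is linearly stable among odd functions, so it is analytic in $a$ by the implicit function theorem. On even functions with zero mean, $\cL$ has one simple eigenvalue near $0$, and the others have positive real parts. Since $\cL U_\theta=0$, we obtain b).

As $a_*\to1$, the operator $\cL_\xi$ converges, in the norm of operators from $H^4$ to $L^2$ and uniformly in $\xi$, to the self-adjoint operator with eigenvalues $(n+\xi)^4-(n+\xi)^2$, $n\in\Z$. For $1/3\le|\xi|\le1/2$ these have modulus at least $8/81$. Hence the resolvent of $\cL_\xi$ is uniformly bounded in the strip for such $\xi$.

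For $|\xi|\le1/3$, the three values with $|n|\le1$ lie in $[-1/4,112/81]$, and the others exceed $4$. So the Riesz projection of $\cL_\xi$ for the circle $|\mu|=3$ has rank three and is analytic in $\xi$. On its kernel the resolvent is uniformly bounded in the strip. On its range we use Cramer's rule. This proves d).

The three eigenvalues are distinct at $\xi=1/3$, where their limits are $-20/81$, $-8/81$ and $112/81$. Their discriminant is analytic, and therefore has finitely many zeros in $[-1/3,1/3]$. Elsewhere the eigenvalues are simple and locally analytic. By Sard's theorem, almost every $-\kappa$ is a regular value of their real parts and is not attained at a zero of the discriminant. The set of pairs in e) is then compact and discrete.
\end{proof}

From now on $a_*\le5/4$ is fixed. We shall use the usual smoothing estimate, which follows from Duhamel's formula for $\partial_t+\partial_x^4$. If a solution of \eqref{KS} satisfies $|u|\le B$ on $\R\times[t-1,t]$, then
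\begin{equation}\label{smooth}
\|u(t)\|_{C^k}\le C_kB(1+B)^{C_k}.
\end{equation}
The next lemma limits the speed of disturbances.

\begin{lm}[Propagation]\label{lm:speed}
On the line or on a circle, let $u$ solve \eqref{KS}, and let $q$ solve \eqref{KS} with a right-hand side $F$. Suppose that $B\ge1$, that $|u|+|q|\lesssim B$, and that $\omega(x,t)>0$ is an integrable weight with
\[
|\omega_t|+B|\omega_x|+B|\omega_{xx}|\lesssim\omega .
\]
Then $w=u-q$ satisfies, with $C$ independent of $B$,
\[
\frac d{dt}\int w^2\omega\,dx\le C(1+\|q_x\|_{L^\infty})\int w^2\omega\,dx+\int F^2\omega\,dx .
\]
\end{lm}

\begin{proof}
Multiply $w_t+w_{xx}+w_{xxxx}+(qw+w^2/2)_x=-F$ by $2w\omega$ and integrate. The convection contributes
\[
\int q_xw^2\omega\,dx-\int\Bigl(qw^2+\frac23w^3\Bigr)\omega_x\,dx ,
\]
which has the required bound. The terms $w_{xx}+w_{xxxx}$ contribute at least $\int w_{xx}^2\omega-C\int(w^2+w_x^2)\omega$. Finally, integration by parts gives $\int w_x^2\omega\le\epsilon\int w_{xx}^2\omega+C_\epsilon\int w^2\omega$.
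\end{proof}

\section{The Modulated States}\label{sec:mod}

\subsection{Solutions of the Averaged System}

\begin{lm}\label{lm:ell}
There is an $\eta\in(0,c_0/4]$ such that, for all small $\delta>0$, the system \eqref{Wh} has a smooth solution $(a_0,m_0)$ on $\T_N\times(-\infty,0)$ with the following properties. The means of $a_0$ and $m_0$ in $y$ are $a_*$ and $0$. Both functions extend holomorphically to $|\Im y|\le\eta|t|$, where
\begin{equation}\label{ell1}
|a_0-a_*|+\sum_{j=1}^6|t|^j\bigl(|\partial_y^ja_0|+|\partial_y^jm_0|\bigr)\lesssim\delta e^{-2\eta|t|/N}.
\end{equation}
For real $y$,
\begin{equation}\label{ell2}
|m_0(y,t)|\lesssim\delta\log N\quad(t\le-\ell),\qquad m_0(y,-6\ell)\ge\frac{c_0}8\,\delta\log N\quad(|y|\le1).
\end{equation}
\end{lm}

\begin{proof}
Define real functions $\tilde a,\tilde m$ by
\[
\tilde m+ic_0\tilde a=-c_0\delta\log\bigl(1-e^{(c_0(t-1)-iy)/N}\bigr).
\]
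They have zero mean and solve $\tilde a_t=\tilde m_y$, $\tilde m_t+c_0^2\tilde a_y=0$. Also $|\tilde a|\le\pi\delta/2$, and the Fourier series gives $\|\nabla\tilde a\|_{L^2(t<0)}\lesssim\delta\sqrt{\log N}$.

\emph{Existence.} On $\T_N\times(-R,0)$, solve
\begin{equation}\label{elleq}
a_{tt}+(\Gamma'(a)a_y)_y=0
\end{equation}
with the boundary values $a_*+\tilde a$. A solution with $|a-a_*|\le2\delta$ is obtained by freezing the coefficient $\Gamma'(a)$ and using the weak maximum principle and Schauder's fixed point theorem. Its mean in $y$ is affine in $t$, and hence equals $a_*$. Testing with $\alpha=a-a_*-\tilde a$ gives
\begin{equation}\label{alpha}
\|\nabla\alpha\|_{L^2}\lesssim\|(\Gamma'(a)-c_0^2)\tilde a_y\|_{L^2}\lesssim\delta^2\sqrt{\log N}.
\end{equation}
The interior estimates of De Giorgi and Schauder allow us to let $R\to\infty$ along a sequence. Call the limit $a_0$, and define $m_0$, with zero mean, by $\partial_ym_0=\partial_ta_0$. Then $\partial_tm_0+\Gamma(a_0)_y$ is independent of $y$ and has zero mean. Thus \eqref{Wh} holds.

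\emph{Analyticity.} Lift $a_0$ to the half plane and rescale the disc of radius $|t|/2$ about $(y,t)$ to the unit disc. There $b=a_0-a_*$ has $C^{2,1/2}$ norm $O(\delta)$. Let $\chi$ be a cutoff in the disc which equals $1$ near the center. For small real $\zeta$, the function $b(y+\zeta\chi,t)$ has the same boundary values as $b$. It solves the equation obtained from \eqref{elleq} by the substitutions
\[
\partial_y\mapsto(1+\zeta\chi_y)^{-1}\partial_y,\qquad\partial_t\mapsto\partial_t-\zeta\chi_t(1+\zeta\chi_y)^{-1}\partial_y .
\]
For $\zeta$ in a fixed small complex disc, this Dirichlet problem is a small perturbation of the one for $\partial_t^2+c_0^2\partial_y^2$. By contraction, it has a unique small solution in $C^{2,1/2}$, which is of size $O(\delta)$ and holomorphic in $\zeta$.

Evaluating at the center, we find that $a_0-a_*$ and $t\partial_ta_0=t\partial_ym_0$ are holomorphic and $O(\delta)$ in $|\Im y|\le4\eta|t|$, for some $\eta>0$. Both have zero mean, so their Fourier series give the additional factor $e^{-2\eta|t|/N}$ in $|\Im y|\le2\eta|t|$. Cauchy's estimate yields \eqref{ell1}.

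\emph{Size of $m_0$.} The equations and \eqref{alpha} give $\|\nabla(m_0-\tilde m)\|_{L^2}\lesssim\delta^2\sqrt{\log N}$. Write $m_0-\tilde m=\sum_{n\ne0}d_n(t)e^{iny/N}$. The trace inequality gives $\sum|n||d_n(t)|^2\lesssim\delta^4\log N$, and hence
\[
\sum_{0<|n|\le N}|d_n(t)|\lesssim\delta^2\log N .
\]
For $t\le-\ell$, the terms with $|n|>N$ contribute $O(\delta)$ by analyticity. Finally, $|\tilde m|\lesssim\delta\log N$, and $\tilde m(y,-6\ell)=c_0\delta(\frac14\log N+O(1))$ for $|y|\le1$. This proves \eqref{ell2}.
\end{proof}

\subsection{Correction to Exponential Order}

We now treat $\theta\in\T$ and $y\in\T_N$ as independent variables. The unknowns are $a(y,t)$, $m(y,t)$ and $W(\theta,y,t)$, with $\avg W=0$. Let $W\mapsto\avg{U^\dagger W}U_\theta$ be the spectral projection for the eigenvalue $0$ in Lemma \ref{lm:cell} b). Set
\[
\sigma=\sigma(W)=-a_*\avg{U^\dagger W},\qquad V=U(\theta;a)+W,\qquad\mathbf D=a^{-1}(\partial_\theta+\partial_y).
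\]
We impose the compatibility condition of \eqref{X},
\begin{equation}\label{compat}
a_t=(m+\sigma)_y,
\end{equation}
and define
\[
\cR(a,m,W)=m_t+W_t+\partial_aU\,(m+\sigma)_y+(V-\sigma)\mathbf D(m+V)+(\mathbf D^2+\mathbf D^4)(m+V).
\]
Then the restriction $\bar u=(m+V)|_{y=\theta}$, a function on $\T_N$ for each $t$, satisfies $\cK\bar u=\cR|_{y=\theta}$.

We call $\partial_y^ja$ and $\partial_y^jm$, $j\ge1$, \emph{small variables of order $j$}. We call $\partial_y^j\sigma$ and $\partial_\theta^i\partial_y^jW$ small variables of order $j+1$. A small variable is \emph{rough} if it contains two or more $\theta$-derivatives. Only the finitely many small variables which occur in $\cR$ are considered. Using the equation of $U$, we can write
\begin{equation}\label{R}
\begin{gathered}
\cR=m_t+\Gamma'(a)a_y+W_t+\cA_aW+B_1(\theta,a)a_y+B_2(\theta,a)m_y+\mathcal H,\\
\cA_aW=\cL_aW-a^{-1}\sigma(W)U_\theta .
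\end{gathered}
\end{equation}
Here $\mathcal H$ is a finite sum of products of small variables, of total order at least two. Each product has at most one rough factor. All coefficients are smooth in $\theta$ and analytic in $a$.

We have $\avg{B_1}=\avg{B_2}=0$. Indeed, the coefficient of $m_y$ is $\partial_aU+U/a$. The coefficient of $a_y$ consists of $U\partial_aU/a$, whose mean is $\Gamma'(a)$, and of terms which are linear in $U$ and its derivatives. The operator $\cA=\cA_{a_*}$ is the sum of $\cL$ and the projection above. On functions with zero mean, its spectrum therefore lies in $\{\Re\mu>0\}$.

\begin{prop}\label{prop:approx}
There is a $\nu>0$ such that, for all small $\delta\ge N^{-1/4}$, there are real functions $a,m,W$, defined for $t\le-\ell$, which satisfy \eqref{compat} and the following estimates for real $y$. With $\varrho(t)=|t|(1+|t|/N)$,
\begin{equation}\label{app1}
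|a-a_*|+|m-m_0|\lesssim\delta e^{-\eta|t|/N},\qquad|a_y|+|a_t|\lesssim\delta/\varrho(t).
\end{equation}
The small variables which are not rough are $O(N^{1/8}|t|^{-1}e^{-\eta|t|/N})$. Moreover,
\begin{equation}\label{app2}
\|e^{\eta\nu|t|}\cK\bar u\|_{L^2(\T_N\times(-\infty,-\ell))}\lesssim N .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. The first approximation.} Put
\[
W_0=-\cA_{a_0}^{-1}\bigl(B_1(\cdot,a_0)\partial_ya_0+B_2(\cdot,a_0)\partial_ym_0\bigr),\qquad z_0=(a_0,\,m_0-\sigma(W_0),\,W_0).
\]
Then $z_0$ satisfies \eqref{compat}. By \eqref{ell1}, its small variables of order $j$ are $O(\delta|t|^{-j}e^{-2\eta|t|/N})$ in $|\Im y|\le\eta|t|$. The terms of order one in \eqref{R} cancel, and by \eqref{Wh} a time derivative raises the order by one. Hence $\cR(z_0)=O(\delta t^{-2}e^{-2\eta|t|/N})$ in this strip.

For functions holomorphic in the strip, define
\[
|F|_t^2=\sum_\pm\int_{\T_N}\int_\T|F(\theta,y\pm i\eta t)|^2\,d\theta\,dy,\qquad
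\|F\|^2=\int_{-\infty}^{-\ell}t^2e^{2\eta|t|/N}|F(t)|_t^2\,dt .
\]
On the Fourier mode $e^{i\xi y}$, $\xi\in N^{-1}\Z$, this is an $L^2$ norm with the weight
\[
w_\xi(t)=|t|e^{\eta|t|/N}(\cosh2\eta\xi t)^{1/2},
\]
which decreases as $t$ increases. We have
\begin{equation}\label{source}
\|\cR(z_0)\|\lesssim\delta(N/\ell)^{1/2}=\delta N^{1/8}.
\end{equation}

Let $\Pi$ be the projection onto the modes $|\xi|\le\nu$, where $\nu\le1$. Let $Y$ be the space of real triples $z=(a',m',W')=\Pi z$ such that $\avg{W'}=0$, the functions $a',m'$ tend to $0$ as $t\to-\infty$, and
\[
\|z\|_Y=\|\nabla_{y,t}a'\|+\|\nabla_{y,t}m'\|+\|W'_t\|+\sum_{i\le4}\|\partial_\theta^iW'\|<\infty .
\]
We use Hardy's inequality and integration from $t=-\infty$ for $a',m'$, the parabolic trace inequality for $W'$, and Bernstein's inequality in $y$. They give, in the whole strip,
\begin{equation}\label{emb}
\begin{gathered}
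\|a'/t\|\lesssim\|z\|_Y,\\
|t|^{1/2}(|a'|+|m'|)+|t|(|W'|+|W'_\theta|)\lesssim e^{-\eta|t|/N}\|z\|_Y .
\end{gathered}
\end{equation}
The same bounds hold for the $y$-derivatives, since $\partial_y$ has norm at most $\nu$ on $Y$.

\emph{Step 2. The linear system.} Given $F_0(y,t)=\Pi F_0$ and $F(\theta,y,t)=\Pi F$, we solve
\begin{equation}\label{lin}
\begin{gathered}
a'_t-m'_y=F_0,\\
\mathcal Mz:=m'_t+c_0^2a'_y+W'_t+\cA W'+B_1(\theta,a_*)a'_y+B_2(\theta,a_*)m'_y=F
\end{gathered}
\end{equation}
by a linear map with $\|z\|_Y\lesssim\|F_0\|+\|F\|$, uniformly in $\nu$.

The average of the second equation is $m'_t+c_0^2a'_y=\avg F$. Thus each Fourier coefficient $Z$ of $m'\pm ic_0a'$ satisfies an equation $Z_t=\lambda Z+G$ with $\lambda=\mp c_0\xi$. Take
\[
Z(t)=\int_{t_\lambda}^te^{\lambda(t-t')}G(t')\,dt',\qquad
t_\lambda=\begin{cases}-\infty&\lambda\le0,\\-\max(\ell,1/\lambda)&\lambda>0.\end{cases}
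\]
For $\lambda\neq0$, on the range of integration,
\[
e^{\lambda(t-t')}\,w_\xi(t)/w_\xi(t')\lesssim e^{-|\lambda||t-t'|/4}.
\]
This is clear for $\lambda<0$. If $\lambda>0$ and $t_\lambda<t'<t$, it holds because $t-t'\le1/\lambda$. If $t<t'<t_\lambda$, the ratio of the weights is at most $(1+\lambda|t-t'|)e^{2\eta|\xi||t-t'|}$, and $2\eta|\xi|\le\lambda/2$. Young's inequality now bounds $\lambda Z$, and then $Z_t$, by $G$ in the weighted norm. For $\lambda=0$ only $Z_t=G$ enters the norm of $Y$. The construction commutes with complex conjugation.

What remains is an equation $W'_t+\cA W'=\tilde F$ with $\avg{\tilde F}=0$. We solve it forward from $t=-\infty$. By Plancherel's theorem and causality, $W'_t$ and $\partial_\theta^iW'$, $i\le4$, are bounded by $\tilde F$ in $L^2$ on every half line $(-\infty,t)$. A decreasing weight is a superposition of indicator functions of such half lines. Hence the weighted bound holds for each mode.

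\emph{Step 3. The contraction.} Let $\mathcal N(z)=\cR(z_0+z)-\cR(z_0)-\mathcal Mz$. We claim that, on the ball $\|z\|_Y\le N^{1/8}$,
\begin{equation}\label{lip}
\|\mathcal N(z)-\mathcal N(\tilde z)\|\lesssim(\nu+\delta+N^{-1/4})\|z-\tilde z\|_Y .
\end{equation}
By \eqref{emb}, $a-a_*$ and all the small variables which are not rough are $O(\delta+N^{-1/4})$ on this ball. The terms to be estimated are those of $\mathcal H$, and the terms of order one with coefficients vanishing at $a=a_*$. We vary one factor at a time.

Suppose first that a small variable is varied and no other factor is rough. We gain $\delta+N^{-1/4}$ from another factor or from the coefficient, unless the term is linear and of order at least two. In that case we gain $\nu$ from a $y$-derivative.

Suppose next that a small variable is varied and another factor is rough. Split the rough factor into its parts from $z_0$ and from the correction. The first is $O(\delta)$ pointwise. The second has norm $O(N^{1/8})$, while the variation is $O(\ell^{-1/2}\|z-\tilde z\|_Y)$ pointwise. Here $N^{1/8}\ell^{-1/2}=N^{-1/4}$.

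Finally, suppose that $a$ is varied in a coefficient. Split one small factor in the same way, choosing the rough one if there is one. The part from $z_0$ is $O(\delta/|t|)$, and the first bound in \eqref{emb} applies. The other part is treated as before. This proves \eqref{lip}.

Fix $\nu$ small, and apply Step 2 with
\[
F_0=\partial_y\sigma(W'),\qquad F=-\Pi\bigl(\cR(z_0)+\mathcal N(z)\bigr).
\]
By \eqref{source} and \eqref{lip}, this defines a contraction of the ball. Let $z$ be its fixed point, and put $(a,m,W)=z_0+z$. Then \eqref{compat} holds, $\Pi\cR=0$, and $\|\cR\|\lesssim N^{1/8}$.

The pointwise bounds follow from \eqref{ell1}, \eqref{emb} and \eqref{compat}, because on the real axis Cauchy's estimate gains $|t|^{-1}$ for each $y$-derivative. Since $\cR$ contains only the modes $|\xi|>\nu$, the Cauchy--Schwarz inequality gives
\[
\int_{\T_N}|\cR(\theta,\theta,t)|^2\,d\theta\le N\int_\T\sup_{y\in\T_N}|\cR|^2\,d\theta\lesssim Ne^{-2\eta\nu|t|}|\cR(t)|_t^2 .
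\]
This proves \eqref{app2}.
\end{proof}

\section{A Priori Estimates}\label{sec:apriori}

Fix $\kappa\le\eta\nu/4$ as in Lemma \ref{lm:cell} e). From now on $a,m,\sigma,V$ are the functions of Proposition \ref{prop:approx} restricted to $y=\theta$. We have
\[
\cK(\bar u+v)=\cK\bar u+Pv+vDv,\qquad Pv=v_t+(V-\sigma)Dv+(D\bar u)v+D^2v+D^4v .
\]
The adjoint of $P$ with respect to $d\theta\,dt$ is
\begin{equation}\label{adj}
P^*=-\partial_t+\cL^*_{a(\theta,t)}+\sum_{j\le3}O\bigl(N^{1/8}/|t|\bigr)\partial_\theta^j,\qquad
\cL_a^*=a^{-4}\partial_\theta^4+a^{-2}\partial_\theta^2-a^{-1}U\partial_\theta .
\end{equation}
In this section $\bx=(x_1,x_2)=(\theta,t)$, the norm $\|\cdot\|$ is that of $L^2(d\theta\,dt)$, and $\|w\|_4=\sum_{j\le4}\|\partial_\theta^jw\|$.

\subsection{Local Estimates}

We begin with a constant $a$ and a quadratic weight. Put $p_*=(0,\kappa)$ and
\[
Q_{a,\varphi}=e^{\varphi}(-\partial_t+\cL_a^*)e^{-\varphi}.
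\]
The dot product on $\mathbb C^2$ is bilinear.

\begin{lm}\label{lm:local}
There are constants $r_0,C_1>0$ and a compact set $\mathfrak B\subset\mathbb C\times\{-i\}$ with
\begin{equation}\label{transv}
|b\cdot e|\gtrsim|e|\qquad(b\in\mathfrak B,\ e\in\R^2),
\end{equation}
such that the following holds. Let $K\ge1$, $h\ge h_0(K)$, $|a-a_*|+|p-p_*|\le r_0$, and
\[
\varphi=p\cdot(\bx-\bx_0)+\frac1{2h^2}H(\bx-\bx_0)\cdot(\bx-\bx_0),
\]
where $H$ is real and symmetric, $|H|\le K$, and $Hb\cdot\bar b\ge1$ on $\mathfrak B$. Then
\[
\|w\|_4\le C_1h\|Q_{a,\varphi}w\|\qquad\text{for all } w\in C_c^\infty\bigl(\{\bx\in\R^2:|\bx-\bx_0|<Kh\}\bigr).
\]
In particular, $C_1$ does not depend on $K$.
\end{lm}

\begin{proof}
After translating $U$, we may take $\bx_0=0$. We use the Bloch transform
\[
\mathsf w(k,\theta)=\sum_{n\in\Z}\hat w(k_1+n,k_2)e^{in\theta},\qquad k\in[-1/2,1/2]\times\R .
\]
Up to a constant it is unitary, and it turns multiplication by $x_n$ into $i\partial_{k_n}$. Let $Q$ be the operator $Q_{a,\varphi}$ with $H=0$. It acts on $\mathsf w(k,\cdot)$ as $\mathsf Q(k+ip)$, where
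\[
\mathsf Q(\zeta)=-i\zeta_2+e^{-i\zeta_1\theta}\cL_a^*e^{i\zeta_1\theta}.
\]

By Lemma \ref{lm:cell} e), when $(a,p)=(a_*,p_*)$ this operator is invertible except at finitely many interior points $k^j$. At each of them it has the simple eigenvalue $0$. This eigenvalue continues analytically, for $k$ near $k^j$ and $(a,p)$ near $(a_*,p_*)$, to an eigenvalue $\lambda_j(k)$. Let $e_j,e_j^*$ be smooth right and left eigenfunctions with $(e_j,e_j^*)_{L^2(\T)}=1$. We have $\partial_{k_2}\lambda_j=-i$ and $\Re\,\partial_{k_1}\lambda_j\ne0$.

Choose cutoffs $\chi_j(k)$ with small supports, equal to $1$ near $k^j$, and then choose $r_0$ small. Let $\mathfrak B$ be the set of all values of $\nabla\lambda_j$ on these supports, for all admissible $a,p$. It satisfies \eqref{transv}. By Lemma \ref{lm:cell} d) and perturbation, for $\mathsf f\in H^4(\T)$,
\begin{align}
\|\mathsf f\|_{H^4}&\lesssim\|\mathsf Q\mathsf f\|_{L^2}+\sum_j\chi_j|(\mathsf f,e_j^*)|&&\text{for all }k,\label{fib1}\\
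\|\mathsf f-(\mathsf f,e_j^*)e_j\|_{H^4}&\lesssim\|\mathsf Q\mathsf f\|_{L^2}&&\text{on }\operatorname{supp}\chi_j .\label{fib2}
\end{align}

Normalize $\|w\|_4=1$. We may assume $\|Q_{a,\varphi}w\|\le1/h$. Below, $O_K$ refers to $L^2$ norms, with constants depending on $K$. On the support of $w$ we have $|\nabla\varphi-p|\le K^2/h$. Hence
\begin{equation}\label{sizes}
Qw=O_K(h^{-1}),\qquad x_nw=O_K(h),\qquad Q(x_nw)=O_K(1),
\end{equation}
and the Bloch transform of $Q_{a,\varphi}w$ is
\begin{equation}\label{expand}
\mathsf Q\mathsf w-h^{-2}\sum_{l,n}H_{ln}(\partial_{\zeta_l}\mathsf Q)\,\partial_{k_n}\mathsf w+O_K(h^{-2}).
\end{equation}

Put $\alpha_j=\chi_j(\mathsf w,e_j^*)$. By \eqref{fib1} and \eqref{sizes}, $\sum\|\alpha_j\|^2\gtrsim1$ for large $h$, and $\nabla\alpha_j=O_K(h)$. Applying \eqref{fib2} to $\partial_{k_n}\mathsf w$ gives
\[
\chi_j\partial_{k_n}\mathsf w=(\partial_{k_n}\alpha_j)e_j+O_K(1)\qquad\text{in }L^2_kH^4_\theta .
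\]
Now pair \eqref{expand} with $\chi_je_j^*$, and use $((\partial_{\zeta_l}\mathsf Q)e_j,e_j^*)=\partial_{k_l}\lambda_j$. We obtain
\[
\|S_j\alpha_j\|\le C\|Q_{a,\varphi}w\|+C_Kh^{-2},\qquad S_j=\lambda_j-h^{-2}(H\nabla\lambda_j)\cdot\nabla_k .
\]
A direct computation gives
\[
[S_j^*,S_j]=2h^{-2}H\nabla\lambda_j\cdot\overline{\nabla\lambda_j}+h^{-4}E_j,
\]
where $E_j$ is a first order operator with coefficients bounded by $C_K$. Therefore
\[
\|S_j\alpha_j\|^2\ge([S_j^*,S_j]\alpha_j,\alpha_j)\ge2h^{-2}\|\alpha_j\|^2-C_Kh^{-3}.
\]
Summing in $j$ and taking $h\ge h_0(K)$ proves the lemma.
\end{proof}

\subsection{Weighted Estimates in a Cone}

Let $1\le\Lambda\le\log N$. For $\theta\in\T_N$, let $|\theta|$ be its distance to $0$. Define
\[
\Omega_j=\{(\theta,t)\in\T_N\times\R:\ |\theta|<j\Lambda|t|,\ t<-(6-j)\ell\},\qquad j=1,\dots,5 .
\]
The weight has to be convex at every scale, while its gradient stays close to $p_*$. For this purpose we use
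\[
\psi=\theta\arctan\frac\theta{|t|}-\frac{|t|}2\log\Bigl(1+\frac{\theta^2}{t^2}\Bigr).
\]
We have $0\le\psi\le\pi|\theta|/2$ and $\nabla^2\psi=|t|^{-1}e\otimes e$, where $e$ is the unit vector orthogonal to $(\theta,t)$.

Let $T=N/(4\Lambda)$, and let $\chi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\begin{gather*}
\Psi=\chi(|t|/T)\,\psi-C_0N\log(1+|t|/T),\\
G(t)=\frac T{|t|(T+|t|)}+\frac N{(T+|t|)^2}.
\end{gather*}
For $|t|\le2T$ the set $\Omega_5$ does not wrap around the circle, so $\Psi$ is smooth on $\Omega_5$. If the constant $C_0$ is large, then on $\Omega_5$
\begin{equation}\label{Psi}
\begin{gathered}
|\Psi|/|t|+|\nabla\Psi|\lesssim\Lambda,\qquad|\nabla^2\Psi|+|t||\nabla^3\Psi|+t^2|\nabla^4\Psi|\lesssim G,\\
\nabla^2\Psi\,b\cdot\bar b\ge c_1G\qquad(b\in\mathfrak B),
\end{gathered}
\end{equation}
with a constant $c_1>0$. To see the last bound, note that the logarithm contributes exactly $C_0N/(T+|t|)^2$, since $b_2=-i$. For $|t|\le T$, the first term of $\Psi$ contributes at least $c/|t|$, by \eqref{transv}. For $T\le|t|\le2T$ it contributes $O(\Lambda/T)=O(N/T^2)$, which is absorbed by the choice of $C_0$.

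Define
\[
\varphi=\kappa t+\frac{\epsilon_1}\Lambda\Psi,\qquad h(t)=\Bigl(\frac{\Lambda}{c_1\epsilon_1G(t)}\Bigr)^{1/2},
\]
where the constant $\epsilon_1>0$ is so small that
\begin{equation}\label{phi}
|\nabla\varphi-p_*|\le r_0/2,\qquad-2\kappa|t|\le\varphi\le-\kappa|t|/2\qquad\text{on }\Omega_5 .
\end{equation}
Since $1/\varrho\lesssim G\lesssim1/\ell$ for $t\le-\ell$,
\begin{equation}\label{h}
\ell\lesssim h^2\lesssim\Lambda\varrho,\qquad h/|t|\lesssim(\Lambda/\ell)^{1/2}.
\end{equation}

\begin{lm}\label{lm:carleman}
There is a $c_2>0$ such that, if $\delta\Lambda\le c_2$, then
\[
\|h^{-1}w\|\lesssim\|e^\varphi P^*e^{-\varphi}w\|\qquad\text{for all } w\in C_c^\infty(\Omega_4).
\]
\end{lm}

\begin{proof}
Write $P_\varphi^*=e^\varphi P^*e^{-\varphi}$, and lift everything to $\theta\in\R$. Let $K$ be a large constant. Let $B$ be a disc which meets $\Omega_4$, with center $\bx_0=(\theta_0,t_0)\in\Omega_5$ and radius $Kh(t_0)$. For large $N$, \eqref{h} shows that $B\subset\Omega_5$, and that $h$, $\varrho$ and $|t|$ vary by at most a factor $2$ on $B$.

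On $B$, replace $a$ by $a(\bx_0)$ and $\varphi$ by its second order Taylor polynomial, and drop the sum in \eqref{adj}. By \eqref{app1}, \eqref{Psi} and \eqref{h}, this changes the coefficients of $P_\varphi^*$ by at most
\[
\frac{CK\delta h}{\varrho}+\frac{C_KN^{1/8}}{|t|}\le\frac1h\Bigl(CK\delta\Lambda+C_K\Lambda^{1/2}N^{-1/4}\Bigr).
\]
Lemma \ref{lm:local} applies to the frozen operator, with $H=h(t_0)^2\nabla^2\varphi(\bx_0)$. If $\delta\Lambda\le c/K$ and $N$ is large, the change is absorbed. The estimate of that lemma then holds for $P^*_\varphi$ on $B$, with the constant $2C_1$.

Apply it to $\vartheta w$, where $\vartheta$ is a standard cutoff for $B$, equal to $1$ on the concentric disc $B'$ of half the radius. This gives
\[
h^{-1}\|w\|_{4,B'}\le C\|P_\varphi^*w\|_{L^2(B)}+\frac C{Kh}\|w\|_{4,B},
\]
with $C$ independent of $K$. Square this inequality and integrate it against $(Kh(t_0))^{-2}d\bx_0$, with $\theta_0$ in one period. By Fubini's theorem,
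\[
\|h^{-1}w\|_4^2\le C\|P_\varphi^*w\|^2+CK^{-2}\|h^{-1}w\|_4^2 .
\]
Fix $K$ so that the last term is absorbed. This also fixes $c_2$.
\end{proof}

\subsection{Ancient Solutions of Large Amplitude}

\begin{prop}\label{prop:ancient}
There is a $c_3>0$ such that the following holds with $A=c_3\sqrt{\log N}$. There are a smooth solution $u^\sharp$ of \eqref{KS} on $\R\times\R$, of period $L=2\pi a_*N$ in $x$, and a time $t^\sharp\in(-N^3,0)$, such that
\begin{gather}
\|u^\sharp(t)-U_*\|_{C^1}\lesssim Ne^{-\eta|t|/N}\qquad(t\le-4N),\label{anc1}\\
\|u^\sharp(t)\|_{L^\infty}\le A=\|u^\sharp(t^\sharp)\|_{L^\infty}\qquad(t\le t^\sharp).\label{anc2}
\end{gather}
\end{prop}

\begin{proof}
Take
\[
\delta=\frac{24A}{c_0\log N},\qquad\Lambda=C_2A,
\]
where the constant $C_2$ is fixed below and does not depend on $c_3$. Then $\delta\Lambda=24C_2c_3^2/c_0\le c_2$ if $c_3$ is small. The other restrictions on $\delta$ and $\Lambda$ hold for large $N$.

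\emph{Step 1. An exact solution in the cone.} By Lemma \ref{lm:carleman} and the Riesz representation theorem, there is a real linear map $\mathcal G$ with
\[
P\mathcal GF=F\ \text{ in }\Omega_4,\qquad\|e^{-\varphi}\mathcal GF\|_{L^2(\Omega_4)}\lesssim[F]:=\|he^{-\varphi}F\|_{L^2(\Omega_4)} .
\]
The coefficients of $P$ are bounded. Those of order at least two are smooth in $\theta$ and Lipschitz in $t$, and that of order one is Lipschitz in $\theta$, all uniformly in $N$. Thus interior parabolic regularity applies on unit squares.

Let $\chi_1$ be a cutoff with bounded derivatives, equal to $1$ on $\Omega_2$ and supported in $\Omega_3$. Then $v=\chi_1\mathcal GF$ satisfies
\[
\|e^{-\varphi}v_t\|+\sum_{j\le4}\|e^{-\varphi}\partial_\theta^jv\|+\sup e^{-\varphi}(|v|+|v_\theta|)\lesssim[F].
\]
Consider the map $F\mapsto-\mathbf 1_{\Omega_1}(\cK\bar u+vDv)$ on the ball $[F]\le1$. By \eqref{app2}, \eqref{phi} and $\kappa\le\eta\nu/4$, its value at $0$ tends to zero in norm as $N\to\infty$. Its Lipschitz constant is at most $C\sup he^\varphi$, which also tends to zero. So it has a fixed point. The corresponding function $\tilde u=\bar u+v$ satisfies
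\begin{equation}\label{cone}
\cK\tilde u=0\ \text{ in }\Omega_1,\qquad\|\cK\tilde u\|_{L^2(t<-\ell)}\lesssim1,\qquad|v|+|v_\theta|\lesssim e^{-\kappa|t|/2}.
\end{equation}

\emph{Step 2. Return to the variable $x$.} Since $m_0$ has zero mean, \eqref{ell1} and Proposition \ref{prop:approx} give $|m|+|\sigma|\lesssim e^{-\eta|t|/N}$ for $t\le-N$. Define
\[
X(\theta,t)=a_*\theta+\int_{-\infty}^t(m+\sigma)(\theta,t')\,dt' .
\]
By \eqref{compat}, this satisfies \eqref{X}. Also $X(\theta+2\pi N,t)=X(\theta,t)+L$. Let $q(X(\theta,t),t)=\tilde u(\theta,t)$. Then $q$ is $L$-periodic, and by \eqref{ell2},
\begin{equation}\label{qb}
|q|+|X_t|\lesssim A,\qquad|q_x|\lesssim1 .
\end{equation}
For $t\le-4N$ the set $\Omega_1$ contains the whole circle. For these times, $q$ solves \eqref{KS} and obeys the bound in \eqref{anc1}. Let $u^\sharp$ be the periodic solution which coincides with $q$ for $t\le-4N$. It is global by \eqref{energy}.

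\emph{Step 3. The amplitude.} Suppose that $|u^\sharp|\le A$ for all $t\le-6\ell$. Let $d(\theta)$ be a smoothing of $|\theta|$ on $\T_N$ at the unit scale, and regard $\omega=e^{-d(\theta)/A}$ as a function of $(x,t)$. Since $\partial_t\theta=-X_t/a$ at fixed $x$, \eqref{qb} shows that Lemma \ref{lm:speed} applies with $B=A$. The growth rate in that lemma is bounded by a constant independent of $A$ and $\Lambda$. We take this constant as $C_2$.

For $t\le-6\ell$, the error $\cK\tilde u$ is supported in $|\theta|\ge\Lambda|t|$, where $\omega\lesssim e^{-C_2|t|}$. Gr\"onwall's inequality and \eqref{cone} give
\[
\int(u^\sharp-q)^2\omega\,dx\Big|_{t=-6\ell}\lesssim1 .
\]
On the other hand, \eqref{ell2} gives $q\ge3A-C$ for $|\theta|\le1$ and $t=-6\ell$. So the integral is at least $cA^2$. For large $N$ this is a contradiction.

Thus $\|u^\sharp(t)\|_{L^\infty}$ exceeds $A$ at some $t\le-6\ell$. It is less than $A$ for $t\le-N^3$, by \eqref{anc1}. Let $t^\sharp$ be the first time at which it equals $A$.
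\end{proof}

\section{Growing Solutions of \eqref{KS}}\label{sec:grow}

The solution $u^\sharp$ starts from $U_*$, whose energy per unit length is a fixed positive number. To use infinitely many such solutions within finite energy, we must start from $0$. We do this by inserting the orbit $g$ of Lemma \ref{lm:cell} c) in the distant past.

\subsection{The Linearized Problem}

In this subsection and the next, $x\in\R/L\Z$. Let
\[
\cP z=z_s+z_{xx}+z_{xxxx}+(gz)_x .
\]
Put $\beta_0=\frac14\min(\mu_0,1/20)$. By Lemma \ref{lm:cell} d), the operator $\cL$ on $\T_N$ has at most $3N$ eigenvalues with $|\Re\mu|\le1/20$. Hence there is a $\beta\in[\beta_0,2\beta_0]$ at distance at least $c/N$ from the real parts of all its eigenvalues. On the line $\Re\mu=\beta$, the resolvent of $\cL^*$ from $L^2$ to $H^4$ is then $O(N^3)$.

\begin{lm}\label{lm:incl}
There is a linear map $F\mapsto z$ such that $\cP z=F$ for $s>-N$, and
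\[
\sum_{j\le1}\Bigl(\|e^{\beta s}\partial_x^jz\|_{L^2(s>-N+1)}+\|e^{\beta s}\partial_x^jz\|_{L^\infty(s>-N+1)}\Bigr)\le e^{CN}\|e^{\beta s}F\|_{L^2(s>-N)} .
\]
\end{lm}

No initial value is prescribed here. This freedom is what allows us to cancel the unstable modes.

\begin{proof}
Write $[w]_\gamma=\|e^{-\gamma s}w\|_{L^2}$. By duality and interior regularity, it is enough to prove
\begin{equation}\label{dual}
[w]_\beta\le e^{CN}[\cP^*w]_\beta
\end{equation}
for smooth $w$ with compact support in $\{s>-N\}$. The operator $\cP^*=-\partial_s+\partial_x^2+\partial_x^4-g\partial_x$ preserves each of the mutually orthogonal classes of functions with frequencies $k\in(\Z+\xi)/a_*$. We may therefore assume that $w$ belongs to one class.

For $s\ge N$ we have $|g-U_*|\lesssim e^{-\mu_0N}\ll N^{-3}$. Plancherel's theorem in $s$ and the resolvent bound give $[w]_\beta\lesssim N^3[\cP^*w]_\beta$ when $w$ is supported in $\{s\ge N\}$. For general $w$, a cutoff on $[N,N+1]$ yields
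\begin{equation}\label{late}
[w]_\beta\lesssim N^3\bigl([\cP^*w]_\beta+[\mathbf 1_{s\le N+1}w]_\beta\bigr).
\end{equation}

Next choose $k_0\in[10,12]$ at distance at least $1/5$ from $|k|$ for every $k$ in the class, and let $\lambda=k_0^4-k_0^2$. Then
\[
|k^4-k^2-\lambda|=\bigl||k|-k_0\bigr|\,(|k|+k_0)(k^2+k_0^2-1)\ge10(1+|k|).
\]
Since $|g|\le1$, Plancherel's theorem gives $[w]_\lambda\le[\cP^*w]_\lambda$ for every compactly supported $w$ in the class. Apply this after cutting $w$ off on $[2N,2N+1]$. As $w$ vanishes for $s\le-N$ and $2\le\lambda-\beta\le12^4$, we obtain
\begin{equation}\label{early}
[\mathbf 1_{s\le N+1}w]_\beta\lesssim e^{CN}[\cP^*w]_\beta+e^{-N}[w]_\beta .
\end{equation}
For large $N$, \eqref{late} and \eqref{early} imply \eqref{dual}.
\end{proof}

\subsection{The Fixed Point}

\begin{prop}\label{prop:burst}
Let $A=c_3\sqrt{\log N}$ and $\tau\in[N^4,2N^4]$. There is a periodic function $q=q_{N,\tau}$ on $\R\times[0,\tau]$ which solves \eqref{KS} with a right-hand side $F$, and has the following properties uniformly in $\tau$.
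\begin{enumerate}
\item[a)] $\|q(0)\|_{C^k}\le C_ke^{-cN}$ for every $k$.
\item[b)] $F=0$ for $t\le\tau-2N^3$, and $|F|\le e^{-cN^4}$.
\item[c)] $|q|+|q_x|\le(\log N)^C$.
\item[d)] $|q|\ge A/2$ for $|x|\le1/N$ and $\tau-1/N\le t\le\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $T_*=\tau-t^\sharp-N+3$, so that $T_*\ge N^4/2$. On the interval $I=(-N+1,\,T_*-N^3)$, put
\[
f(s)=u^\sharp(s-T_*)-U_*,\qquad r(s)=g(s)-U_* .
\]
By \eqref{anc1}, $\|f(s)\|_{C^1}\le e^{-\eta N^2/2}$ on $I$. Since $g$, $U_*$ and $U_*+f$ solve \eqref{KS}, the function $g+f+z$ is a solution on $I$ if and only if
\begin{equation}\label{zeq}
\cP z=-\bigl(rf+fz+z^2/2\bigr)_x .
\end{equation}

Given $F_1$, let $z$ be the solution from Lemma \ref{lm:incl}. Map $F_1$ to the right side of \eqref{zeq}, extended by zero outside $I$. Consider this map on the ball $\|e^{\beta s}F_1\|_{L^2}\le e^{-\eta N^2/4}$. Since $\beta_0\le\beta\le\mu_0/2$, its value at $0$ has norm $O(N^{1/2}e^{-\eta N^2/2})$. Its Lipschitz constant is at most $e^{CN}e^{-\eta N^2/4}$. It is therefore a contraction of the ball, and \eqref{zeq} has a solution with
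\[
|z|+|z_x|\le e^{-\eta N^2/5}e^{-\beta s}\qquad\text{on } I .
\]

Let $\chi(s)$ be a cutoff equal to $1$ for $s\le T_*-N^3-1$ and to $0$ for $s\ge T_*-N^3$. Define
\[
q(t)=u^\sharp(s-T_*)+\chi(s)\bigl(r(s)+z(s)\bigr),\qquad s=t-N+3 .
\]
For $-1\le t\le0$ this is the solution $g+f+z$, which is $O(e^{-cN})$. So a) follows from \eqref{smooth}. The error in the equation is
\[
F=\chi'(r+z)+(\chi^2-\chi)(r+z)(r+z)_x .
\]
On its support, $s\ge N^4/4$ and $t\ge\tau-N^3-1$. This gives b).

Finally, $t=\tau$ corresponds to $s-T_*=t^\sharp$. By \eqref{anc2} and \eqref{smooth}, we have $|u^\sharp_x|+|u^\sharp_t|\le A^C$ up to that time. This gives c). It also gives d), after a translation in $x$ which moves a maximum point of $|u^\sharp(t^\sharp)|$ to the origin.
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider all pairs $(N,\tau)$ with $N\ge N_1$ and $\tau\in[N^4,2N^4]\cap N^{-1}\Z$. There are $N^5+1$ of them for each $N$. To each pair assign an interval of length $2N^{10}+2$. Place these intervals side by side, in the order of increasing $N$, to the right of the support of $\phi$. Their centers satisfy $|x_{N,\tau}|\le C_\phi N^{16}$.

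Let $\chi_N$ be cutoffs equal to $1$ on $[-N^{10},N^{10}]$ and supported in $(-N^{10}-1,N^{10}+1)$, with derivatives bounded uniformly in $N$. Set
\[
u_0(x)=\phi(x)+\sum_{N,\tau}\chi_N(x-x_{N,\tau})\,q_{N,\tau}(x-x_{N,\tau},0).
\]
By Proposition \ref{prop:burst} a), the sum is a Schwartz function, and each of its seminorms tends to zero as $N_1\to\infty$. Fix $N_1$ so that $u_0$ lies in the given neighbourhood. The solution $u$ is bounded on bounded time intervals.

Let $t$ be large. Choose one of the pairs with $\tau-1/N\le t\le\tau$, and translate so that $x_{N,\tau}=0$. Suppose that the second alternative in \eqref{alt} fails. Then $|u|\le B:=2N^4$ on $\R\times[0,t]$. Apply Lemma \ref{lm:speed} to $u$ and $q=q_{N,\tau}$, with
\[
\omega=\exp\bigl(-\sqrt{1+x^2}/B\bigr).
\]
The two initial values agree for $|x|\le N^{10}$. By Proposition \ref{prop:burst} b) and c),
\[
\int(u-q)^2(x,t)\,\omega\,dx\le N^C\Bigl(e^{(\log N)^CN^4}e^{-N^6/2}+e^{(\log N)^CN^3}e^{-cN^4}\Bigr)\le N^{-2}.
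\]
If $\|u(t)\|_{L^\infty}\le A/4$, then by d) the left side is at least $cA^2/N$, which is impossible. Hence
\[
\|u(t)\|_{L^\infty}>\frac{c_3}4\sqrt{\log N}\ge\frac{c_3}{10}\sqrt{\log t},
\]
because $t\le N^5$. This proves \eqref{alt} with $c_*=c_3/10$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
For $n\ge2$, let $O_n$ be the set of $u_0\in L^2(\R)$ such that $\|u(t)\|_{L^\infty}>\frac12c_*\sqrt{\log t}$ for some $t>n$. It is open by continuous dependence.

It contains every datum from Theorem \ref{thm:main}. This is clear if the first alternative in \eqref{alt} occurs at some $t>n$. Otherwise, for each large $t$ there is an $s\le t$ with $\|u(s)\|_{L^\infty}>t\ge s$. Since $u$ is bounded on bounded time intervals, $s\to\infty$ as $t\to\infty$, and again $u_0\in O_n$.

These data are dense in $L^2(\R)$. Hence $\bigcap_nO_n$ is a dense $G_\delta$ set, and its elements have the stated property.
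\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
The solution is bounded for $t\le2$. Thus \eqref{upper} gives the upper bound, and shows that $\sup_{s\le t}\|u(s)\|_{L^\infty}\le t$ for large $t$. The lower bound follows from \eqref{alt}.
\end{proof}

\end{document}
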